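\documentclass[10pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\P{\mathbb{P}}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\O{\mathcal{O}}
\def\Y{\mathcal{Y}}
\def\m{\mathfrak{m}}
\def\p{\mathfrak{p}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{Nm}

\title[Calabi-Yau varieties with weak approximation]
{Calabi-Yau varieties over $\Q$ with weak approximation in every dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\geq 4$ we find simply connected Calabi-Yau varieties over $\Q$ whose rational points are dense in the adelic points.
For $n\geq 5$ they make up a positive proportion of an explicit family, every member of which satisfies weak approximation away from $2$.
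Over an arbitrary number field, the same varieties satisfy simultaneous approximation at the archimedean places and the places of degree one.
Over $\Q(i)$ we obtain examples in every dimension $n\geq 2$.
\end{abstract}
\maketitle

\section{Introduction}

A smooth variety $X$ with a rational point over a number field $k$ satisfies {\it weak approximation} if $X(k)$ is dense in $\prod_{v\in\Sigma}X(k_v)$ for every finite set $\Sigma$ of places.
This is much stronger than Zariski density.
Even if finitely many places are excluded, it implies that the rational points are not thin, over $k$ and over every finite extension \cite[Theorem 3.5.7, Proposition 3.2.1]{Se}.
Beyond rationally connected varieties, natural candidates are the {\it strict} Calabi-Yau varieties.
These are the smooth projective varieties that are simply connected over $\C$, have trivial canonical bundle, and carry no non-zero holomorphic $j$-form for $0<j<\dim X$.

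Suzuki \cite{Su} constructed strict Calabi-Yau varieties over $\Q$ of every dimension with Zariski dense rational points, and proved potential density for general members of his families.
Finer results mostly concern K3 surfaces.
Their rational points are known not to be thin in many cases, usually after a field extension \cite{CZ, GM, GHJX}.
Swinnerton-Dyer \cite{SD} proved $2$-adic density for some diagonal quartics, and Pannekoek \cite{P} proved $p$-adic density for certain Kummer surfaces.
Konstantinou-Navone-Spencer \cite{KNS} have recently found a Kummer surface whose rational points are $p$-adically dense for each prime $p$.
In the opposite direction, Hashimoto-Honigs-Lamarche-Vogt \cite{HHLV} showed that weak approximation fails on certain Calabi-Yau threefolds.

The purpose of this note is to replace Zariski density by weak approximation in Suzuki's theorem.
The main result (Theorem \ref{main}) is that {\it for every $n\geq 4$ there is a strict Calabi-Yau $n$-fold $X$ over $\Q$ which has a rational point and satisfies weak approximation.
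Moreover, for every number field $k$, the set $X(k)$ is dense in $\prod_{v\in\Sigma}X(k_v)$ whenever each $v\in\Sigma$ is archimedean or has $k_v=\Q_p$.}
The places allowed here have density one.
For $n\geq 5$ our varieties depend on two forms of degree $n-3$ in $n-3$ variables.
The conclusion holds away from $2$ for every member of the family, and at $2$ under a congruence condition modulo $4$.
We do not obtain approximation at the remaining places of a general number field.

The main difficulty is to approximate at several places at once.
In Section \ref{Tate} we use torsion points of large prime order on Tate curves to move a point at one place while leaving all the other places untouched.
In Section \ref{C1} we apply this to a family of twists of a Kummer surface.
That section also uses an idea from \cite{P}: two multiples of one point of an elliptic curve define a point on a rational curve in the Kummer surface.
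The essential feature of the result is that no exceptional odd places appear as the twist varies.
This allows us to pass to higher dimensions, first over $\Q(i)$ (Section \ref{C2}) and then over $\Q$ (Section \ref{C3}).
The geometric construction used there is due to Borcea \cite{Bo} and Voisin \cite{V}.
It was iterated by Cynk-Hulek \cite{CH} and combined with Weil restriction by Cynk-Sch\"utt \cite{CS}.

Throughout, $K=\Q(i)$ and $\O=\Z[i]$.
We use freely that density in $\prod_{v\in\Sigma}X(k_v)$ is a birational property of smooth geometrically integral varieties.

\section{Rational points near a multiplicative fiber}\label{Tate}

Let $S$ be a smooth projective surface over a totally imaginary number field $L$, and let $\Sigma$ be a finite set of finite places of $L$.
We write
\[
\Y\subset \prod_{w\in\Sigma}S(L_w)
\]
for the set of tuples $x$ such that all of $\prod_{w\mid\infty}S(L_w)\times\{x\}$ lies in the closure of $S(L)$.
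This set is closed.
If $\varphi$ is a dominant rational self-map of $S$ over $L$ which is regular at each entry of $x\in\Y$, then $\varphi(x)\in\Y$.
Indeed, $\varphi$ preserves rational points and has dense image on complex points.

A point of $S(L_w)$ is {\it generic} if it lies on no curve defined over $L$.
Generic points are dense by Baire's theorem.
Fix $v\in\Sigma$, and put $F=L_v$, with normalized valuation $\ord$.
For subsets $A,B\subset S(F)$ we write $A\Rightarrow B$ if, for every tuple $y=(y_w)_{w\in\Sigma\setminus\{v\}}$ of generic points,
\[
A\times\{y\}\subset\Y \quad\text{implies}\quad B\times\{y\}\subset\Y .
\]
This relation is transitive and holds when $A\supset B$.
If $A\Rightarrow B_j$ for all $j$, then $A\Rightarrow\overline{\bigcup B_j}$.
If $A\Rightarrow B$, then $\gamma A\Rightarrow\gamma B$ for every $L$-automorphism $\gamma$ of $S$.
By an {\it arc} we mean an analytically embedded one-dimensional disc in $S(F)$.

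Assume now that $S\to\P^1$ is a genus one fibration over $L$.
Assume also that it has a reduced fiber which is a cycle of $r\geq 3$ smooth rational curves, with all components and nodes defined over $L$.

\begin{lem}\label{move}
Let $C,C'$ be adjacent components of the cycle, and let $x'\in C'(F)$ be a point other than a node.
Suppose that $x\in C(F)$ is not a node but is sufficiently close to one.
Then $A\Rightarrow\{x'\}$ for every arc $A$ which meets $C$ transversally at $x$.
\end{lem}

\begin{proof}
We first recall the Tate uniformization near the cycle; see \cite[Chapters IV, V]{Si}.
Let $t$ be a local parameter on the base, and let $F\{t\}$ be the henselian ring of convergent power series.
Choose as origin a section over $F\{t\}$ passing through $C$.
The smooth locus of the fibration is then the N\'eron model of an elliptic curve with split multiplicative reduction.
This curve is the Tate curve with the same $j$-invariant, and its parameter $q\in F\{t\}$ vanishes to order $r$.
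After an analytic change of $t$ we have $q=\kappa t^r$ with $\kappa\in F^*$.

For small $t\neq0$, the $F$-points of the fiber form the group $F^*/q^{\Z}$.
We write $[u]_t$ for the class of $u$.
Tate's series remain analytic at $q=0$, where they parametrize the smooth locus of a nodal cubic.
Hence $(u,t)\mapsto[u]_t$ is an analytic chart on $S(F)$ around each point of $C(F)$ other than the nodes, and the nodes correspond to $u=0,\infty$.
The section $t\mapsto[t]_t$ of the N\'eron model passes through a component adjacent to $C$.
After composing the uniformization with inversion if necessary, this component is $C'$.
Translating by this section, we can write
\[
x=[u]_0,\qquad x'=\lim_{t\to0}[u't]_t\qquad (u,u'\in F^*).
\]

Next we introduce global self-maps, as in \cite{BT}.
Let $H$ be an ample divisor on $S$ over $L$, of degree $e$ on the fibers.
For $z$ on a smooth fiber, let $\tau(z)$ be the class of $ez-H$ in the Jacobian of that fiber.
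For $N\geq1$, the map
\[
\varphi_N(z)=z+N\tau(z)
\]
is a dominant rational self-map of $S$ over $L$, regular on the smooth fibers.
Near the cycle we have $\tau(z)=ez-h(t)$ for a section $h$ of the N\'eron model.
The section $rh$ lies in the identity component, so $rh(t)=[h_1(t)]_t$ with $h_1$ analytic and $h_1(0)\neq0$.

Put $t'=u't/u$, so that $q=\kappa't'^r$ with $\kappa'=\kappa(u/u')^r$.
If $x$ is close enough to a node, then $|\ord u|$ is so large that
\[
\ord\kappa'\neq0\qquad\text{and}\qquad \nu:=er\ord u-\ord h_1(0)\neq0 .
\]
Choose $\epsilon=\pm1$ so that $\theta=\kappa'^{\epsilon}$ has positive valuation.
For a large prime $\ell\equiv\epsilon\pmod r$, consider the fiber
\[
t'=\theta^{(\ell-\epsilon)/r},\qquad\text{on which}\qquad q=\theta^{\ell}.
\]
These fibers tend to the cycle as $\ell\to\infty$.
By transversality they contain points $z_\ell\in A$ with $z_\ell\to x$.
Let $\eta_\ell$ be the class of $t'$ in $F^*/\theta^{\ell\Z}$.
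It is killed by $\ell$, and $z_\ell+\eta_\ell\to x'$.

Now let $y=(y_w)$ be a generic tuple with $A\times\{y\}\subset\Y$.
Each $y_w$ lies on a smooth fiber.
Let $J_w$ be the group of $L_w$-points of its Jacobian.
It is a profinite group whose order involves only finitely many primes.
For large $\ell$, the $\ell$-primary part of
\[
F^*/\theta^{\ell\Z}\times\prod_{w\neq v}J_w
\]
is therefore the group of order $\ell$ generated by $(\theta,0)$.
The element $(\tau(z_\ell),\tau(y))$ has non-trivial $\ell$-primary component for large $\ell$.
Indeed, the homomorphism $\ord\colon F^*/\theta^{\ell\Z}\to\Z/\ell$ sends $r\tau(z_\ell)$ to $\nu$.

The closure of the positive multiples of this element is a closed subgroup, so it is the product of its primary parts.
It thus contains $(\eta_\ell,0)$.
Since $\Y$ is closed and contains every $\varphi_N(z_\ell,y)$, we get $(z_\ell+\eta_\ell,y)\in\Y$.
Letting $\ell\to\infty$ gives $(x',y)\in\Y$.
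\end{proof}

\section{Construction I}\label{C1}

Let $L$ be a number field containing $K$, and let $d\in L^*$.
The elliptic curve
\[
E\colon y^2=x^3-dx
\]
has an action of $\O$ given by $i(x,y)=(-x,iy)$, under which $a\in\O$ acts on the tangent space as multiplication by $a$.
Let $O$ be the origin and $T=(0,0)$, so that $E[1+i]=\{O,T\}$.
Let $S=S_d$ be the Kummer surface of $E\times E$.
It is the K3 surface birational to
\[
z^2=x_1x_2(x_1^2-d)(x_2^2-d).
\]
Let $\Gamma$ be the group of $L$-automorphisms of $S$ generated by $\mathrm{GL}_2(\O)$ and the translations by $\{O,T\}^2$.
We write $\sigma_a(P_1,P_2)=(P_1,P_2+aP_1)$ for $a\in\O$.

Let $G\subset S$ be the exceptional curve over $(O,O)$, and let $D_j\subset S$ be the smooth rational curve given by $P_j=O$.
Over a completion of $L$, the functions
\[
\zeta=(\log P_1)^2,\qquad \lambda=\log P_2/\log P_1
\]
are analytic coordinates on $S$ near $G\setminus D_1$, and $\sigma_a(\zeta,\lambda)=(\zeta,\lambda+a)$.
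The slope $\lambda$ identifies $G$ with $\P^1$ over $L$.
The curves $D_1$ and $D_2$ meet $G$ transversally at $\lambda=\infty$ and $\lambda=0$.

Consider the four curves $P_j=O$ and $P_j=T$ $(j=1,2)$, together with the four exceptional curves over $\{O,T\}^2$.
They form a cycle of eight $(-2)$-curves, with all components and nodes defined over $L$.
Their sum is nef, reduced, connected and of square zero.
It is therefore a fiber of a genus one fibration over $L$ \cite[Chapter 2, Proposition 3.10]{Hu}.
So Lemma \ref{move} applies with $C=G$ and $C'=D_1$.

Let $v$ be a finite place of $L$ above a prime $\p$ of $\O$.
We call $v$ {\it admissible} if $L_v=K_\p$ and if, in the case $\p=(1+i)$, the element $d$ is not a square in $L_v$.
Fix a finite set $\Sigma$ of admissible places and a place $v\in\Sigma$, and use the notation of Section \ref{Tate}.
Let $\O_F$ be the ring of integers of $F=L_v=K_\p$, with maximal ideal $\m$.
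We put
\[
\Omega=\overline{\bigcup_{\gamma\in\Gamma}\gamma D_1(F)}\subset S(F).
\]

\begin{lem}\label{arc}
Every arc $A$ meeting $G$ transversally satisfies $A\Rightarrow\Omega$.
\end{lem}

\begin{proof}
Let $\lambda_0$ be the slope of the intersection point.
Since $\Omega$ is invariant under the exchange of the two factors, we may assume $\lambda_0\in\O_F$.
Let $x'\in D_1(F)$ be a point other than a node.
As $\O$ is dense in $\O_F$, there is $a\in\O$ for which $\lambda_0+a$ is non-zero and as small as we wish.
Lemma \ref{move} then gives $\sigma_aA\Rightarrow\{x'\}$.
But $\sigma_a$ fixes $D_1$ pointwise, so $A\Rightarrow\{x'\}$.
Hence $A\Rightarrow D_1(F)$.

Applying this to an arc in $D_2(F)$ and exchanging the factors, we obtain $D_1(F)\Rightarrow D_2(F)$.
The set of $\gamma\in\Gamma$ with $D_1(F)\Rightarrow\gamma D_1(F)$ is closed under products.
It contains the exchange of the factors and the stabilizer of $D_1$.
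These generate $\Gamma$, by the Euclidean algorithm in $\O$.
Thus $D_1(F)\Rightarrow\Omega$.
\end{proof}

A point of $S(F)$ outside the sixteen exceptional curves is represented by a pair of $F$-points on a quadratic twist
\[
E_c\colon cy^2=x^3-dx .
\]
The element $c\in F^*/F^{*2}$ is uniquely determined, and we call it the {\it class} of the point.

\begin{lem}\label{cyclic}
The set $\Omega$ contains a neighborhood of $G(F)$.
It equals $S(F)$ unless $\p\mid5$ and $\ord d$ is odd.
In that case it contains all points of at least three of the four classes.
\end{lem}

\begin{proof}
Let $M\subset E_c(F)$ be a closed submodule which is topologically generated over $\O$ by one point $P$.
Every pair $(aP,bP)$ is carried into $\{O\}\times E_c$ by an element of $\mathrm{GL}_2(\O)$.
So $\Omega$ contains the points represented by pairs in $M$, and by translation also those represented by pairs in $M+\{O,T\}$.
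The logarithm identifies a neighborhood of the origin in $E_c(F)$ with $\O_F$, which gives the first assertion.

The logarithm also shows that
\[
E_c(F)\cong\O_F\times E_c(F)_{\mathrm{tors}}
\]
as profinite $\O$-modules.
The second factor is a finite submodule of $E(\overline F)_{\mathrm{tors}}\cong K/\O$, so it is cyclic.
By the Chinese remainder theorem, the product of $\O_F$ and the prime-to-$\p$ torsion is topologically cyclic.
It remains to examine the $\p$-primary torsion.
If $\p=(1+i)$, it is $\{O,T\}$, because $d$ is not a square in $F$.
Hence $\Omega=S(F)$ in this case.

Let $\p=(\pi)$ be odd, of norm $N$, and let $p$ be the rational prime below it.
On the curve $y^2=x^3-x$, the reduction of $\pi$ is inseparable of degree $N$.
It is purely inseparable, since either $N=p$ or the reduction is supersingular.
So the formal power series $[\pi](t)/t$ has constant term $\pi$ and Weierstrass degree $N-1$.
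By Eisenstein's criterion, each non-zero $\p$-torsion point of this curve generates a totally ramified extension of $F$ of degree $N-1$.

Now $E_c$ becomes isomorphic to this curve over $F((dc^2)^{1/4})$.
The ramification index of that extension divides $4$, and it divides $2$ if $\ord d$ is even.
So $E_c(F)[\p]\neq0$ forces $N=5$ and $\ord d$ odd.
Finally, the Galois characters on $E_c[\p]$ and $E_{c'}[\p]$ differ by the quadratic character of $cc'$.
Hence $E_c(F)[\p]\neq0$ for at most one class $c$.
\end{proof}

The exceptional case cannot be avoided in Section \ref{C3}.
We treat it with a second elliptic fibration.

\begin{lem}\label{five}
In all cases, $\Omega\Rightarrow S(F)$.
\end{lem}

\begin{proof}
We may assume that $\p\mid5$ and $\ord d$ is odd.
Multiplying $d$ by a square in $L$ replaces $E$ by a quadratic twist and changes neither $S$ nor $\Gamma$.
So we may assume $\ord d=1$.
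Put
\[
s=\frac{y_2/x_2}{y_1/x_1},\qquad \xi=\frac1{x_2},\qquad \eta=s^2\xi\Bigl(x_1+\frac d{x_1}\Bigr).
\]
Since $s^2(x_1-d/x_1)=x_2-d/x_2$, these functions identify $S$ birationally with
\[
\eta^2=1-2\delta\xi^2+d^2\xi^4,\qquad \delta=d(1-2s^4).
\]
This is an elliptic fibration over the $s$-line.
We take $(\xi,\eta)=(0,1)$, which is the curve $G$, as the zero section.
The sum $(\xi'',\eta'')$ of $(\xi,\eta)$ and $(\xi',\eta')$ is given by Euler's formulas
\begin{align*}
\xi''&=\frac{\xi\eta'+\xi'\eta}{1-d^2\xi^2\xi'^2},\\
\eta''&=\frac{(\eta\eta'-2\delta\xi\xi')(1+d^2\xi^2\xi'^2)+2d^2\xi\xi'(\xi^2+\xi'^2)}{(1-d^2\xi^2\xi'^2)^2}.
\end{align*}

For transcendental $s\in\O_F$, let $Z_s$ be the set of points of the fiber with $\xi\in\O_F$ and $\eta\equiv1\pmod\m$.
Let $Z$ be the union of these sets.
Then $\Gamma Z$ contains every generic point of $S(F)$.
Indeed, translation by $T$ acts as $x\mapsto-d/x$, so we can arrange that $\ord x_1\leq\ord x_2\leq0$.
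Such a point has $s,\xi\in\O_F$ and
\[
\eta=(1-d\xi^2)\,\frac{1+d/x_1^2}{1-d/x_1^2}\equiv1\pmod\m .
\]

Since $\delta,d\in\m$, Euler's formulas show that $Z_s$ is a pro-$5$ group.
They also show that the sets $\{\xi\in\m^j\}$ are subgroups, and that $\xi(\mu z)\equiv\mu\,\xi(z)$ modulo $\m\,\xi(z)$ for $\mu\geq 1$.
The class of a non-zero point of $Z_s$ is $\xi(1-d\xi^2)$, which equals $\xi$ modulo squares.
So if $\mu\equiv2\pmod5$, multiplication by $\mu$ is a bijection of $Z_s$ which changes the class of every non-zero point.
By Lemma \ref{cyclic},
\begin{equation}\label{cover}
Z\subset\Omega\cup\mu(Z\cap\Omega).
\end{equation}

Let $y=(y_w)$ be a generic tuple with $\Omega\times\{y\}\subset\Y$.
The $L_w$-points of the fiber through $y_w$ form a profinite group.
Choose a prime $\mu\equiv2\pmod5$ which divides the order of none of these groups.
Then $y'=\mu^{-1}y$ is well defined, and it is again generic.

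Take a small open subgroup $A$ of some $Z_s$.
It is an arc transversal to $G$, and $A\subset\Omega$ by Lemma \ref{cyclic}.
We multiply $A\times\{y\}$ fiberwise by positive integers tending to $\mu^{-1}$ in $\prod_{\ell\neq\mu}\Z_\ell$.
As $\mu^{-1}A=A$, this gives $A\times\{y'\}\subset\Y$.
By Lemma \ref{arc}, $\Omega\times\{y'\}\subset\Y$.
Multiplying by $\mu$ and using \eqref{cover}, we find $Z\times\{y\}\subset\Y$.
Thus $\Omega\Rightarrow Z$.
Since $\Omega$ is $\Gamma$-invariant and $\Gamma Z$ is dense, the lemma follows.
\end{proof}

It remains to find a product of arcs from which to start.

\begin{lem}\label{start}
There are arcs $A_w\subset S(L_w)$ for $w\in\Sigma$, each transversal to $G$ and containing a dense set of generic points, such that $\prod_{w\in\Sigma}A_w\subset\Y$.
\end{lem}

\begin{proof}
For each prime $\p$ of $\O$ below $\Sigma$, choose a transcendental integer $\alpha_\p$ of $K_\p$.
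For $w\mid\p$, let $A_w$ be the arc given by $\lambda=\alpha_\p$ and $|\zeta|\leq\varepsilon$, with $\varepsilon$ small.
A curve over $L$ other than $G$ meets $G$ at algebraic slopes only.
So no curve over $L$ contains $A_w$, and each one meets it in finitely many points.
Hence all but countably many points of $A_w$ are generic.

Let $(P_w)$ generate a dense subgroup of the compact torus $\prod_{w\mid\infty}E(L_w)$.
Such tuples are dense, and their non-zero multiples have the same property.
For $w\in\Sigma$, let $\zeta_w\in L_w$ satisfy $|\zeta_w|\leq\varepsilon$.
By weak approximation on $D_2\cong\P^1$, the closure of $S(L)$ contains the tuple with entries $(P_w,O)$ at infinity and with coordinates $(\zeta_w,0)$ at $w\in\Sigma$.
Applying $\sigma_a$, we see that it contains the tuple with entries $(P_w,aP_w)$ and $(\zeta_w,a)$.

Choose $a\in\O$ close to every $\alpha_\p$.
By adding multiples of a highly divisible integer, we keep this property and bring $(aP_w)$ close to any given point of the torus.
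The lemma follows.
\end{proof}

\begin{thm}\label{K3}
For every $d\in L^*$ and every finite set $\Sigma$ of admissible places, $S_d(L)$ is dense in
\[
\prod_{w\mid\infty}S_d(L_w)\times\prod_{w\in\Sigma}S_d(L_w).
\]
In particular, if $d\in K^*$ is not a square in $\Q_2(i)$, then $S_d$ satisfies weak approximation over $K$.
\end{thm}

\begin{proof}
We start from the inclusion $\prod A_w\subset\Y$ of Lemma \ref{start}.
By Lemmas \ref{arc} and \ref{five}, we have $A_v\Rightarrow S(L_v)$ for each $v\in\Sigma$.
Generic points are dense in both $A_w$ and $S(L_w)$, and $\Y$ is closed.
So we may replace the factors $A_v$ by $S(L_v)$ one at a time.
\end{proof}

\section{Construction II}\label{C2}

Call an involution of a smooth projective variety a {\it reflection} if its fixed locus is a non-empty divisor.
This divisor is then smooth.
Let $\iota,\iota'$ be reflections of $V,V'$, with fixed divisors $\Delta,\Delta'$.
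We write $V*V'$ for the quotient by $(\iota,\iota')$ of the blow-up of $V\times V'$ along $\Delta\times\Delta'$.
The following lemma is standard \cite{Bo,V,CH}.

\begin{lem}\label{BV}
Suppose that $V$ is a strict Calabi-Yau variety, and that $V'$ is a strict Calabi-Yau variety or a curve of genus one.
Then $V*V'$ is a strict Calabi-Yau variety, and $(\iota,1)$ induces a reflection of it.
\end{lem}

\begin{proof}
We may work over $\C$.
The fixed locus of $(\iota,\iota')$ on the blow-up is the exceptional divisor, so the quotient is smooth.
A reflection changes the sign of a nowhere vanishing top form.
The holomorphic forms on $V\times V'$ are spanned by $1$, $\omega$, $\omega'$ and $\omega\wedge\omega'$, where $\omega,\omega'$ are the top forms of the factors.
The invariant ones are spanned by the first and the last.
The last has a simple zero along the exceptional divisor, so it descends to a nowhere vanishing form.

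The lifts of $(\iota,\iota')$ to the universal cover of the blow-up generate a group with quotient $V*V'$.
Each lift has a fixed point; when $V'$ is a curve, this is because the lifts act on $\C$ by $z\mapsto a-z$.
By \cite{A}, the quotient of a simply connected manifold by a properly discontinuous group generated by elements with fixed points is simply connected.

Finally, the fixed locus of the induced involution is the image of the strict transforms of $\Delta\times V'$ and $V\times\Delta'$.
\end{proof}

The scalar $i\in\mathrm{GL}_2(\O)$ induces the involution
\[
\iota(x_1,x_2,z)=(-x_1,-x_2,-z)
\]
of $S_d$.
A point $P\in E\times E$ with $iP=\pm P$ lies in $\{O,T\}^2$.
So the fixed locus of $\iota$ consists of the four exceptional curves over these points, and $\iota$ is a reflection.
The invariant functions $f=x_1^2/d$, $\rho=x_2/x_1$ and $\beta=z/(dx_1)$ satisfy
\[
\beta^2=\rho(f-1)(\rho^2f-1).
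\]
This equation does not involve $d$.
Let $R$ be the smooth locus of the surface that it defines.
Putting $u=x_1$, we see that $S_d$ is birational to the double cover
\begin{equation}\label{double}
u^2=d\,f(x),\qquad x\in R .
\end{equation}

For the second factor we use the pencils of Calabi-Yau hypersurfaces that appear in the first construction of \cite{Su}.
Let $m\geq1$, and let $g_1,g_2$ be forms of degree $m+1$ in $m+1$ variables with integer coefficients.
We assume that the hypersurface $g_1+ig_2=0$ in $\P^m$ is smooth.
We also assume that $g_1=g_2=0$ is smooth of codimension two (empty if $m=1$).
Define
\[
Y\colon\quad 2ab\,g_1=(a^2-b^2)\,g_2\qquad\text{in }\P^1\times\P^m ,
\]
where $[a:b]$ is the coordinate on $\P^1$.

The variety $Y$ is the double cover of the blow-up of $\P^m$ along $g_1=g_2=0$, branched along the two smooth fibers $g_1\pm ig_2=0$.
So it is smooth, and the covering involution $[a:b]\mapsto[-b:a]$ is a reflection.
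It is a curve of genus one if $m=1$.
If $m\geq2$, it is a strict Calabi-Yau variety by adjunction and the Lefschetz theorem.
Its function field is obtained from that of an affine chart $\A^m\subset\P^m$ by adjoining the square root of
\[
g=g_1^2+g_2^2 .
\]

At the prime $2$ we will use the following condition:
\begin{equation}\label{star}
g_1\text{ has no zero in }\P^m(\F_2),\qquad g_2\equiv0\pmod4 .
\end{equation}
The norm form of $\F_{2^{m+1}}/\F_2$ shows that this congruence condition can be met.
The smoothness assumptions hold on a dense Zariski open set.
So a positive proportion of all pairs $(g_1,g_2)$, ordered by height, satisfy both.

Under \eqref{star}, the value of $g$ at a primitive integral vector over $\Q_2$ or $\Q_2(i)$ is congruent modulo $16$ to the square of a unit.
Hence all values of $g$ over either field are squares.

\begin{thm}\label{gauss}
The variety $X=S_2*Y$ is a strict Calabi-Yau variety of dimension $m+2$.
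The set $X(K)$ is dense in $\prod_{v\in\Sigma}X(K_v)$ for every finite set $\Sigma$ of places not containing $(1+i)$.
If \eqref{star} holds, then $X$ satisfies weak approximation over $K$.
\end{thm}

\begin{proof}
The first assertion is Lemma \ref{BV}.
The variety $X$ is birational to $u^2=2g(y)f(x)$, where $x\in R$ and $y\in\A^m$.
Let $(x_v,y_v,u_v)$, for $v\in\Sigma$, be local points with $u_v\neq0$.
Choose $y\in\A^m(K)$ close to every $y_v$, and put $d=2g(y)$.
Then \eqref{double} has local points close to $(x_v,u_v)$, and Theorem \ref{K3} approximates them by a $K$-point.
Under \eqref{star} the place $(1+i)$ is admissible, because $2$ is not a square in $\Q_2(i)$.
\end{proof}

\section{Construction III}\label{C3}

We now descend to $\Q$.
Let $\Delta\subset S_{1+i}$ be the fixed divisor of $\iota$.
Blow up the Weil restriction $\Res_{K/\Q}S_{1+i}$ along $\Res_{K/\Q}\Delta$, and let $V$ be the quotient by $\Res_{K/\Q}\iota$.
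Then
\[
V_K=S_{1+i}*S_{1-i},
\]
so $V$ is a strict Calabi-Yau fourfold over $\Q$.
The Galois conjugate automorphisms $(\iota,1)$ and $(1,\iota)$ induce the same reflection of $V_K$.
This reflection is therefore defined over $\Q$.

For $n=4$ we put $X=V$, and we set $m=0$, $g_1=1$ and $g_2=0$.
For $n\geq5$ we put $X=V*Y$, where $Y$ is as in Section \ref{C2} with $m=n-4$.
By Lemma \ref{BV}, $X$ is a strict Calabi-Yau $n$-fold over $\Q$.
Taking the norm $\Nm=\Nm_{K/\Q}$ of the equation $u^2=(1+i)f(x)$, we see that $X$ is birational to
\begin{equation}\label{model}
z^2=2\Nm(f(x))\,g(y),\qquad x\in\Res_{K/\Q}R,\quad y\in\A^m .
\end{equation}

We will approximate the value of $f$ first, by means of the smooth variety
\[
W\colon\quad z^2=2\Nm(d)\,g(y)\neq0,\qquad d\in\Res_{K/\Q}\A^1,\quad y\in\A^m .
\]

\begin{lem}\label{W}
The variety $W$ is rational over $\Q$.
\end{lem}

\begin{proof}
Put $d'=(1+i)\bigl(g_1(y)+ig_2(y)\bigr)d$.
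The equation becomes $z^2=\Nm(d')$.
Hence $W$ is an open subset of the product of $\A^m$ with the cone over a conic that has a rational point.
\end{proof}

\begin{thm}\label{main}
Let $n\geq4$, and let $X$ be the strict Calabi-Yau $n$-fold over $\Q$ defined above.
Let $k$ be a number field.
Let $\Sigma$ be a finite set of places of $k$, each of which is archimedean or satisfies $k_v=\Q_p$.
If $n\geq5$, assume either that \eqref{star} holds or that $\Sigma$ contains no place above $2$.
Then $X(k)$ is dense in $\prod_{v\in\Sigma}X(k_v)$.

In particular, $X(\Q)\neq\emptyset$, and $X$ satisfies weak approximation over $\Q$ away from $2$.
It satisfies weak approximation over $\Q$ if $n=4$ or if \eqref{star} holds.
\end{thm}

\begin{proof}
Put $L=k\otimes_\Q K$.
It is a product of one or two number fields containing $K$, and we will apply Theorem \ref{K3} to each factor.

It is enough to approximate local points $(x_v,y_v,z_v)$ of \eqref{model} with $z_v\neq0$.
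Here $x_v\in R(L\otimes_kk_v)$, and $(f(x_v),y_v,z_v)$ is a point of $W(k_v)$.
By Lemma \ref{W}, there is a point $(d,y,z)\in W(k)$ as close as we wish to it for all $v\in\Sigma$.
Then $f(x_v)/d$ is close to $1$.
So we can write
\[
u_v^2=d\,f(x_v)
\]
with $u_v\in L\otimes_kk_v$ and $u_v/d$ close to $1$.
Thus $(x_v,u_v)$ defines local points of the model \eqref{double} of $S_d$ at the places of $L$ above $v$.

We check that the finite places among these are admissible.
If $k_v=\Q_p$, then $L\otimes_kk_v=K\otimes_\Q\Q_p$ is a product of completions of $K$.
If moreover $p=2$, then $g(y)$ is a square in $\Q_2$.
The equation of $W$ then gives $\Nm(d)\in2\,\Q_2^{*2}$, so $d$ is not a square in $\Q_2(i)$.

By Theorem \ref{K3}, there is an $L$-point $(x,u)$ of \eqref{double} close to every $(x_v,u_v)$.
We have
\[
\bigl(z\Nm(u/d)\bigr)^2=2\Nm(d)\,g(y)\Nm\bigl(f(x)/d\bigr)=2\Nm(f(x))\,g(y).
\]
So $\bigl(x,\,y,\,z\Nm(u/d)\bigr)$ is a $k$-point of \eqref{model} close to $(x_v,y_v,z_v)$ for every $v\in\Sigma$.

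Finally, \eqref{model} has real points with $z\neq0$, because its right-hand side is a norm from $\C$.
Taking $k=\Q$ and $\Sigma=\{\infty\}$ gives $X(\Q)\neq\emptyset$.
\end{proof}

\begin{rem}
One would like weak approximation at all places of every number field, and we do not prove this.
Lemma \ref{move} holds at every finite place.
The obstacle is Lemma \ref{cyclic}: when $L_v\neq K_\p$, the $\O$-module $E_c(L_v)$ is not topologically cyclic, and the curves $\gamma D_1$ are not dense in $S(L_v)$.
The same need for complex multiplication over the ground field is why these constructions start in dimension four over $\Q$.
\end{rem}

\end{document}
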